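# Curves on arbitrary smooth complete intersections: the sharp range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^N$ be any smooth complex hypersurface of degree $d\ge4$. We prove that the space of rational curves of each degree on $X$ is irreducible, normal and of the expected dimension if $N\ge 2d-2$. For maps of large degree from a curve of positive genus, the same holds if $N\ge2d$. Both bounds are sharp, and we obtain the sharp bounds for complete intersections of every multidegree. The main step is a bound for the Fujita invariants of all subvarieties of a smooth complete intersection.

## 1. Introduction

We work over $\mathbb C$, and varieties are integral. Throughout, $X\subset\mathbb P^N$ is a smooth complete intersection of type $(d_1,\dots,d_r)$, with all $d_i\ge2$. Its dimension is $n=N-r\ge2$ and its index is
$$\iota=N+1-\sum d_i .$$
We write $H$ for the hyperplane class and its pullbacks, so $-K_X=\iota H$. Let $C$ be a smooth projective curve of genus $g$. The scheme $\operatorname{Mor}_e(C,X)$ of maps of degree $e$ has expected dimension
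$$\mu(e)=\iota e+n(1-g).$$

For a *general* hypersurface of degree $d\le N-2$, Riedl and Yang [RY], building on [HRS], proved that $\operatorname{Mor}_e(\mathbb P^1,X)$ is irreducible of the expected dimension. We settle the corresponding problem for *every* smooth $X$, which is stated for hypersurfaces in the introduction of [BR].

**Problem.** For which degrees and dimensions do the spaces of rational curves on every smooth $X$ have the expected dimension in all degrees? Are they then irreducible?

### Previous results

For an arbitrary smooth hypersurface of degree $d$, the following was known.

- Coskun and Starr [CS] treated cubics. Lehmann and Tanimoto [LT] obtained the expected dimension for quartics of dimension at least 5.
- Browning and Sawin [BS], improving on Browning and Vishe [BV], proved irreducibility and the expected dimension for $N\ge2^{d-1}(2d-1)$ by the circle method. This method was extended to complete intersections in [BVY]. Hase-Liu [HL] extended it to positive genus, for $N>2^d(d-1)$ and large $e$.
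- In 2026 Hase-Liu proved a function field Birch theorem with $N$ quadratic in $d$, and a quadratic range for spaces of morphisms has been announced. See the accounts in [Bu, §1.1] and [Mi, §1].
- For a fixed $e$, Beheshti and Riedl [BR] proved irreducibility and the expected dimension when $d\le(N+e)/(e+1)$.
- For $e=1$, Yu [Yu] recently proved the Debarre–de Jong conjecture: the scheme of lines has the expected dimension if $d\le N$. Canning [Can] conjectured the same for all smooth Fano complete intersections and proved cases of low degree, including $\sum d_i\le7$.

### New results

**Theorem A.** *Suppose $\iota>n/2$. For every $e\ge1$, the scheme $\operatorname{Mor}_e(\mathbb P^1,X)$ is a reduced local complete intersection of pure dimension $\iota e+n$, and the general member of each component is free. If also $\iota\ge3$, it is irreducible and normal.*

**Theorem B.** *Suppose $\iota>n/2+1$. For every $C$ of genus $g$ and every $e>2gn$, the scheme $\operatorname{Mor}_e(C,X)$ is an irreducible normal local complete intersection of dimension $\mu(e)$. Its singular locus has codimension at least $e+1-2gn$.*

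For hypersurfaces, $\iota>n/2$ means $N\ge2d-2$, and $\iota>n/2+1$ means $N\ge2d$. Proposition 7.1 shows that, for every multidegree, the first hypothesis is necessary in genus zero and the second is necessary in positive genus.

The extra condition $\iota\ge3$ in Theorem A excludes only the quadric surface, cubic threefolds and threefolds of type $(2,2)$. For these, double covers of lines form an extra component.

Both theorems rest on a statement about subvarieties. We call a morphism *generically finite* if it is generically finite onto its image. For a projective variety $Y$ with a generically finite morphism to $X$, and a resolution $\widetilde Y$, the *Fujita invariant* is
$$a(Y)=\inf\{t\in\mathbb Q_{>0}: K_{\widetilde Y}+tH\text{ is big}\}.$$
It can be computed on any terminal projective model of $Y$ that maps to $X$. We put $a(\text{point})=0$.

**Theorem C.** *Let $X$ have arbitrary index, let $Y\to X$ be generically finite, and put $m=n-\dim Y$.*

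1. *We have $a(Y)\le\max\{\iota-m,\ \lfloor n/2\rfloor+1\}$.*
2. *If $\iota>n/2$, $m\ge1$ and $a(Y)=\iota$, then $m\ge\iota-1$.*
3. *If $\iota>n/2+1$, then $a(Y)<\iota$ unless $Y$ maps birationally onto $X$.*

Part (3) says that the geometric exceptional set in Manin's conjecture, as defined in [LST], is empty in this range.

We also prove Canning's conjecture. For hypersurfaces, the following is Yu's theorem.

**Theorem D.** *Let $B$ be a closed subvariety of the Fano scheme of lines $F(X)$ whose lines sweep out a subvariety of codimension $m$ in $X$. Then*
$$\dim B\le\max\{n+\iota-3-2m,\ n-2\}.$$
*In particular, if $X$ is Fano, every component of $F(X)$ has the expected dimension $n+\iota-3$.*

### The method

In §3 we work with cones of lines, as do Ito and Miura [IM]. They expand the equations of $X$ at a point $p$, which describes the scheme $F_p(X)$ of lines through $p$. They then compute on cones $\operatorname{Cone}Z$ swept out by families $Z$ of lines through $p$. The degree of such a cone equals its multiplicity at the vertex. So the unknown geometry of $Z$ cancels, and only the degrees of the defining equations remain.

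We use these cones to test the conormal spaces of a subvariety, where Ito and Miura test Seshadri constants. A similar cancellation occurs here: a line bundle on the resolved cone that is trivial over the vertex is a multiple of $H$. The defining equations give a vanishing theorem (§2) that bounds this multiple, and Theorem D follows (§3). Cones of lines were applied to the Debarre–de Jong conjecture in [LaT] and [Yu], and our computation on the cone parallels Yu's. The vanishing theorem replaces his Chern class inequality and works in every codimension.

For curves of higher degree, we need a substitute for the cone: a large subvariety on which the relevant class is again proportional to $H$. We find one in a fibre of a Mori contraction (§4). The passage from Fujita invariants to dimensions (§5) follows ideas of [LT] and [LRT]. Irreducibility then comes from the connectedness of complete intersections (§6).

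### Results quoted

We use Kawamata–Viehweg vanishing and the cone, contraction and basepoint-free theorems [KM]. We also use the following.

**(Q1) Relative minimal models** [BCHM, Theorem 1.2]. A projective variety with a generically finite morphism to $X$ is birational over $X$ to a projective $\mathbb Q$-factorial terminal variety whose canonical class is nef over $X$.

**(Q2) Subadjunction** [FG, Theorem 4.1]. Let $(Y,D)$ be a projective log canonical (lc) pair, with $D$ an effective $\mathbb Q$-divisor. Let $W$ be a minimal lc centre. Then $W$ is normal, and $(K_Y+D)|_W\sim_{\mathbb Q}K_W+\Delta$ for some $\Delta\ge0$ with $(W,\Delta)$ klt.

**(Q3) Ambro–Fujino vanishing** [F1, Theorem 2.2]. In the setting of (Q2), let $L$ be Cartier with $L-(K_Y+D)$ ample. Then $H^0(Y,L)\to H^0(W,L|_W)$ is surjective.

**(Q4) Weak positivity** [Cam, Theorem 4.13], [F2, Theorem 1.1]. Let $\pi:\mathcal Y\to C$ be a surjective morphism from a smooth projective variety to a smooth projective curve. Let $(\mathcal Y,\Delta)$ be lc with $\Delta\ge0$. If $q>0$ and $q(K_{\mathcal Y/C}+\Delta)$ is Cartier, then $\pi_*\mathcal O(q(K_{\mathcal Y/C}+\Delta))$ is zero or a nef vector bundle.

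## 2. A vanishing theorem from the defining equations

**Proposition 2.1.** *Let $u:W\to X$ be a morphism from a smooth projective variety, and let $0\le m<\dim W$. If a line bundle $A$ has a nonzero map to $u^*(\Omega^m_X(m))$, then $A$ is not big.*

*Proof.* Put $V=H^0(\mathbb P^N,\mathcal O(1))$ and $G=\bigoplus_i\mathcal O_X(1-d_i)$. Since $X$ is smooth, the differentials of its equations and the Euler sequence give inclusions of subbundles
$$G\subset\Omega_{\mathbb P^N}(1)|_X\subset V\otimes\mathcal O_X .$$
Let $J=(V\otimes\mathcal O_X)/G$. Then $\Omega_X(1)$ is a subbundle of $J$, so $\Omega_X^m(m)$ is a subbundle of $\Lambda^mJ$. There is an exact Koszul complex of vector bundles
$$0\to E_m\to\dots\to E_0\to\Lambda^mJ\to0,\qquad E_j=\Lambda^{m-j}V\otimes\operatorname{Sym}^jG.\tag{1}$$
Each $E_j$ is a direct sum of bundles $\mathcal O_X(-k)$ with $k\ge0$.

Suppose $A$ is big. By Kodaira's lemma, after replacing $W$ by a smooth birational model, we can write $A\sim_{\mathbb Q}P+E$. Here $P$ is nef and big, and $E$ is effective with simple normal crossing support. Put $A'=A-\lfloor E\rfloor$, which still has a nonzero map to $u^*\Lambda^mJ$.

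For $k\ge0$ we have $A'+kH\sim_{\mathbb Q}(P+kH)+\{E\}$. Kawamata–Viehweg vanishing and Serre duality give
$$H^j(W,-A'-kH)=0\qquad(j<\dim W).$$
Hence $H^j(W,u^*E_j(-A'))=0$ for $0\le j\le m$. The complex (1) stays exact after pullback, so $H^0(W,u^*\Lambda^mJ(-A'))=0$. This is a contradiction. ∎

The line bundles we test arise as follows. Let $\nu:Y\to X$ be a morphism from a smooth variety of dimension $n-m$. Since $\Lambda^{n-m}T_X\cong\Omega_X^m(\iota)$, twisting $\Lambda^{n-m}d\nu$ gives a map
$$\gamma_Y:\ \mathcal O_Y\bigl(-K_Y-(\iota-m)H\bigr)\longrightarrow\nu^*\bigl(\Omega^m_X(m)\bigr).\tag{2}$$
Wherever $d\nu$ is injective, $\gamma_Y$ is nonzero. Its image there is the determinant of the conormal space, twisted by $\mathcal O(m)$.

## 3. Testing on the cone of lines

*Proof of Theorem D.* Let $Y$ be the variety swept out by the lines of $B$. Put $s=\dim Y=n-m$ and $k=\dim B+1-s$. We may assume $\dim B\ge n-1$, that is, $k\ge m$.

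Choose a resolution $\widetilde Y\to Y$ that is an isomorphism over the smooth locus $Y_{\rm sm}$. A rational map from a smooth variety to a projective variety is defined in codimension one. So over some smooth dense open $B^\circ\subset B$, the map from the universal line to $Y$ lifts to $\widetilde Y$.

Let $\delta$ be the degree of $-K_{\widetilde Y}$ on the lifted lines. These lines dominate $\widetilde Y$. A general one therefore has globally generated normal bundle, of rank $s-1$ and degree $\delta-2$. Hence
$$\dim B\le\delta+s-3.\tag{3}$$

Fix a general $p\in Y_{\rm sm}$. Let $Z\subset F_p(X)$ be the closure of a $k$-dimensional component of the set of lines of $B^\circ$ through $p$. Let $\widetilde Z$ be a resolution of $Z$, and let $W\to\widetilde Z$ be the pullback of the universal line. The evaluation map
$$u:W\to\operatorname{Cone}Z\subset Y$$
is birational onto the cone and contracts a section $Z_0$ to $p$. Thus $H$ is big on $W$, and $\dim W=k+1>m$.

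On the neighbourhood $u^{-1}(Y_{\rm sm})$ of $Z_0$, the pullback of $(\det N^*_{Y_{\rm sm}/X})(m)$ is a line subbundle of $u^*(\Omega_X^m(m))$. Extend it to a saturated subsheaf $A$ on $W$. Then $A$ is reflexive of rank one, hence invertible.

Both $A$ and $H$ are trivial on $Z_0$, and $\operatorname{Pic}W=\mathbb ZH\oplus\operatorname{Pic}\widetilde Z$. So $A=tH$ for an integer $t$. Proposition 2.1 gives $t\le0$.

On the open part of $W$ lying over $B^\circ$, the map $u$ lifts to $\widetilde Y$. There the pullback of $\gamma_{\widetilde Y}$ factors through $A$, because $A$ is saturated. It is nonzero along $Z_0$. Restricting it to a fibre of $W\to\widetilde Z$ gives
$$\delta-(\iota-m)\le t\le0 .$$
With (3), this yields $\dim B\le n+\iota-3-2m$.

Finally, $F(X)$ is locally defined by $\sum(d_i+1)$ equations in the Grassmannian, so its components have dimension at least $n+\iota-3$. If $\iota\ge1$, this number is at least $n-2$, and equality follows. ∎

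## 4. Testing on fibres of Mori contractions

We first extend the test to singular pairs.

**Proposition 4.1.** *Let $Y$ be a normal projective variety of dimension $n-m$, and let $\nu:Y\to X$ be generically finite. Let $\Delta\ge0$ be a $\mathbb Q$-divisor with $K_Y+\Delta$ $\mathbb Q$-Cartier, and put*
$$\Theta=-(K_Y+\Delta)-(\iota-m)H.$$
*Let $Y^\circ\subset Y_{\rm sm}\setminus\operatorname{Supp}\Delta$ be the dense open set where $d\nu$ is injective. Let $h:T\to Y$ be a morphism from a smooth projective variety, with $\dim T>m$ and $h(T)\cap Y^\circ\ne\emptyset$. Then $h^*\Theta$ is not big.*

*Proof.* Put $\mathcal E=\nu^*(\Omega_X^m(m))$. Choose $q>0$ with $q\Delta$ integral and $q\Theta$ Cartier. On $Y_{\rm sm}$, the $q$-th power of (2), multiplied by an equation of $q\Delta$, gives a map
$$\mathcal O_Y(q\Theta)\to\operatorname{Sym}^q\mathcal E .$$
Both sheaves are locally free on the normal variety $Y$, so the map extends to $Y$. It vanishes nowhere on $Y^\circ$, so its pullback to $T$ is nonzero.

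Over $h^{-1}(Y^\circ)$, the image of (2) defines a line subbundle of $h^*\mathcal E$. After replacing $T$ by a smooth birational model, it extends to a line subbundle $A\subset h^*\mathcal E$.

The map $h^*\mathcal O(q\Theta)\to\operatorname{Sym}^qh^*\mathcal E$ factors through the subbundle $A^{\otimes q}$ generically, hence everywhere. So $qA-qh^*\Theta$ is linearly equivalent to an effective divisor. If $h^*\Theta$ were big, then $A$ would be big, contrary to Proposition 2.1. ∎

The next two lemmas are standard in adjunction theory. We include their proofs.

**Lemma 4.2.** *Let $(W,\Delta)$ be a projective klt pair of positive dimension, and let $H$ be a nef and big Cartier divisor. If $K_W+\Delta\equiv-\tau H$, then $\dim W\ge\tau-1$.*

*Proof.* Let $t$ be an integer with $0<t<\tau$. Then $-tH$ has no sections, and its higher cohomology vanishes by Kawamata–Viehweg. So $t$ is a root of $\chi(W,-tH)$, which is a polynomial in $t$ of degree $\dim W$. Hence $\lceil\tau\rceil-1\le\dim W$. ∎

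**Lemma 4.3.** *Let $Y$ be a projective $\mathbb Q$-factorial terminal variety, $H$ a Cartier divisor, and $R$ an extremal ray. Suppose $H\cdot R>0$ and $(K_Y+\tau H)\cdot R=0$ for some $\tau>1$. Then there are a normal subvariety $W\subset Y$ of positive dimension and a klt pair $(W,\Delta)$ such that $H|_W$ is ample and $K_W+\Delta\equiv-\tau H|_W$.*

*Proof.* Let $\varphi:Y\to S$ be the contraction of $R$. Then $H$ is $\varphi$-ample, and $K_Y\equiv-\tau H$ on each fibre. If $S$ is a point, take $W=Y$ and $\Delta=0$.

Otherwise, choose a fibre $F=\varphi^{-1}(z)$ of positive dimension and a very ample divisor $P$ on $S$. Let $P_1,\dots,P_k$ be general members of $|P|$ through $z$, and put $D=\sum\varphi^*P_i$. Let $c$ be the log canonical threshold of $D$.

A fixed divisor over $Y$ with centre in $F$ has multiplicity at least $k$ in the pullback of $D$. So $c<1$ for large $k$. By Bertini's theorem on a log resolution, $(Y,cD)$ is then klt outside $F$.

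Let $W$ be a minimal lc centre of $(Y,cD)$. Then $W\subset F$, so $D|_W\equiv0$. Now (Q2) gives the required $\Delta$, and it remains to show that $W$ is not a point.

Put $L=-H+\ell\varphi^*P$. Since $\tau>1$, the divisor $L-(K_Y+cD)$ is $\varphi$-ample, and it is ample for $\ell\gg0$. If $W$ were a point, (Q3) would give a section of $L$ not vanishing at $W$. But $F$ is connected of positive dimension, so it contains a curve through $W$. The divisor $L$ has negative degree on this curve, a contradiction. ∎

**Proposition 4.4.** *Let $Y$ be a projective $\mathbb Q$-factorial terminal variety of dimension $n-m>0$. Let $Y\to X$ be generically finite, with $K_Y$ nef over $X$. Then $K_Y+bH$ is nef for*
$$b=\max\{\iota-m,\ \lfloor n/2\rfloor+1\}.$$

*Proof.* Suppose not. Since $H$ is nef, the cone theorem gives a $K_Y$-negative extremal ray $R$, spanned by a curve, with $(K_Y+bH)\cdot R<0$. This curve is not contracted in $X$, because $K_Y$ is nef over $X$. So $H\cdot R>0$, and $(K_Y+\tau H)\cdot R=0$ for some rational $\tau>b$.

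Take $(W,\Delta)$ from Lemma 4.3. The map $W\to X$ is finite because $H|_W$ is ample. Since $b$ is an integer, Lemma 4.2 gives $\dim W\ge b>n/2$. Thus $m'=n-\dim W$ satisfies
$$m\le m'<\dim W .$$

Apply Proposition 4.1 to the pair $(W,\Delta)$, with $T$ a resolution of $W$. It shows that $(\tau-\iota+m')H$ is not big on $W$. Hence $\tau\le\iota-m'\le\iota-m\le b$, a contradiction. ∎

*Proof of Theorem C.* We may assume $\dim Y>0$. By (Q1), we may also assume that $Y$ is as in Proposition 4.4. Then $K_Y+tH$ is big for all $t>b$, which proves (1).

For (2) and (3), suppose $\iota>n/2$. Then $b\le\iota$, so $a(Y)\le\iota$ and $K_Y+\iota H$ is nef. Assume $a(Y)=\iota$. Then $K_Y+\iota H$ is not big, and it is semiample by the basepoint-free theorem.

Let $F$ be a general fibre of the associated fibration. It is terminal, has positive dimension, and meets $Y^\circ$. In particular $F\to X$ is generically finite. Moreover
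$$K_F=K_Y|_F\equiv-\iota H.$$
Hence $a(F)=\iota$, and $\dim F\ge\iota-1$ by Lemma 4.2.

(2) The restriction of $-K_Y-(\iota-m)H$ to $F$ is numerically equivalent to $mH$, which is big. Apply Proposition 4.1 to $(Y,0)$, with $T$ a resolution of $F$. It gives $\dim F\le m$, so $m\ge\iota-1$.

(3) Here $\iota>\lfloor n/2\rfloor+1$. Part (1) applied to $F$ forces $\dim F=n$, so $F=Y$. The ramification divisor of $Y\to X$ is effective and has class $K_Y+\iota H\equiv0$, so it is zero. The finite part of the Stein factorization of $Y\to X$ is therefore étale in codimension one, and hence étale by purity. Since $X$ is simply connected, $Y\to X$ is birational. ∎

## 5. Dimensions of families of maps

**Lemma 5.1.** *Let $M\subset\operatorname{Mor}_e(C,X)$ be a locally closed subvariety, with $e\ge0$. For $c\in C$, let $Y_c$ be the closure of $\{f(c):f\in M\}$. For very general $c$,*
$$\dim M\le a(Y_c)\,e+\dim Y_c .$$

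*Proof.* Let $\mathcal Y$ be a resolution of the closure of the image of $C\times M\to C\times X$. Let $\pi:\mathcal Y\to C$ be the projection. For general $c$, the fibre $\mathcal Y_c$ is a resolution of $Y_c$. Let $s$ be its dimension. If $s=0$, then $M$ is a point, so assume $s>0$.

After shrinking $M$, we may assume that $M$ is smooth and that $C\times M\to\mathcal Y$ is a morphism. Each $f\in M$ gives a section $\sigma_f$ of $\pi$, with normal bundle $\mathcal N_f$. This bundle has rank $s$, and its degree $-K_{\mathcal Y/C}\cdot\sigma_f$ is independent of $f$.

The map $T_fM\to H^0(\mathcal N_f)$ is injective, since its composite with the map to $H^0(f^*T_X)$ is injective. For general $f$, its image generates $\mathcal N_f$ generically, by generic smoothness. So there is an injection $\mathcal O_C^s\to\mathcal N_f$ whose cokernel has length $\deg\mathcal N_f$. Hence
$$\dim M\le h^0(\mathcal N_f)\le-K_{\mathcal Y/C}\cdot\sigma_f+s.\tag{4}$$

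Choose $c$ so that all the numbers $h^0(\mathcal Y_c,iK_{\mathcal Y_c}+jH)$, for $i,j\in\mathbb Z$, take their generic values. Fix a rational $t>a(Y_c)$. Let $\Delta=(t/k)D$, where $k>t$ is an integer and $D\in|kH|$ is general on $\mathcal Y$. Then $(\mathcal Y,\Delta)$ is klt.

For $q$ sufficiently divisible, $L=\mathcal O(q(K_{\mathcal Y/C}+\Delta))$ has sections on $\mathcal Y_c$. So $\pi_*L\neq0$, and $\pi_*L$ is nef by (Q4). The sections $\sigma_f$ dominate $\mathcal Y$. For general $f$, the evaluation map $\pi^*\pi_*L\to L$ therefore restricts to a nonzero map $\pi_*L\to\sigma_f^*L$. Thus $\deg\sigma_f^*L\ge0$, that is,
$$-K_{\mathcal Y/C}\cdot\sigma_f\le te .$$
Substitute this in (4) and let $t$ decrease to $a(Y_c)$. ∎

Define a closed subset $\Sigma_e\subset\operatorname{Mor}_e(C,X)$ as follows.

- If $g=0$, it consists of the nonfree maps, for which $f^*T_X$ is not globally generated.
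- If $g\ge1$, it consists of the maps with $H^1(C,f^*T_X)\ne0$.

In both cases $\operatorname{Mor}_e(C,X)$ is smooth of dimension $\mu(e)$ outside $\Sigma_e$.

**Proposition 5.2.**

1. *If $g=0$ and $\iota>n/2$, then $\dim\Sigma_e\le\mu(e)-1$. If also $\iota\ge3$, then $\dim\Sigma_e\le\mu(e)-2$.*
2. *If $\iota>n/2+1$, then for all $g,e\ge0$,*
$$\dim\Sigma_e\le(\iota-1)e+n-1+gn=\mu(e)-(e+1-2gn).$$

*Proof.* Choose distinct points $c_1,\dots,c_g$ such that $D=\sum c_i$ satisfies $H^1(\mathcal O_C(D))=0$. For $g=0$, take $D=0$.

Let $M$ be an irreducible component of $\Sigma_e$. Let $M'$ be a reduced irreducible component of a nonempty fibre of the evaluation map $M\to X^g$ at these points. Then $\dim M'\ge\dim M-gn$.

We claim that evaluation at a general $c\in C$ does not map $M'$ dominantly to $X$. Suppose it does. Then for general $f\in M'$, the space $T_fM'\subset H^0(f^*T_X(-D))$ generates $f^*T_X(-D)$ generically. For $g=0$, this says that $f$ is free. For $g\ge1$, it gives an injection $\mathcal O_C(D)^n\to f^*T_X$ with torsion cokernel, so $H^1(f^*T_X)=0$. Both conclusions contradict $f\in\Sigma_e$.

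Lemma 5.1 applied to $M'$ now gives a subvariety $Y\subsetneq X$ with
$$\dim M\le a(Y)\,e+\dim Y+gn.\tag{5}$$

In case (2), Theorem C(1) gives $a(Y)\le\iota-1$, and the bound follows.

In case (1), we have $e\ge1$ because constant maps are free. Theorem C(1) gives $a(Y)\le\iota$, so $\dim M\le\iota e+n-1$. Equality requires that $Y$ be a divisor with $a(Y)=\iota$. By Theorem C(2), this forces $\iota\le2$. ∎

## 6. Proof of Theorems A and B

In both theorems we have $\iota\ge2$ and $e>2gn$. In Theorem B we have $\iota\ge3$. Write $\mu=\mu(e)$.

**The space of coefficients.** Let $\mathcal L$ be a Poincaré bundle on $C\times\operatorname{Pic}^eC$. Its direct image on $\operatorname{Pic}^eC$ is a vector bundle of rank $e+1-g$. Let $\mathbb P\to\operatorname{Pic}^eC$ be the projective bundle whose fibre over $L$ is the space of lines in $H^0(C,L)^{N+1}$.

Let $F_1,\dots,F_r$ be the equations of $X$. The conditions
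$$F_i(s_0,\dots,s_N)=0\quad\text{in }H^0(C,L^{d_i})$$
define a closed subscheme $Q\subset\mathbb P$, the space of quasi-maps. It is the zero scheme of a section of a vector bundle of rank $\sum(d_ie+1-g)$. So each component of $Q$ has dimension at least
$$g+(N+1)(e+1-g)-1-\sum(d_ie+1-g)=\mu .$$
The open subscheme where the $s_j$ have no common zero is $\operatorname{Mor}_e(C,X)$.

Each fibre of $Q\to\operatorname{Pic}^eC$ is an intersection of hypersurfaces in a projective space, with expected dimension $\mu-g\ge1$. Such an intersection is nonempty and connected, whatever its actual dimension. Hence $Q$ is nonempty and connected.

**The boundary.** A point of $Q\setminus\operatorname{Mor}_e(C,X)$ is determined by its base divisor, of some degree $k$ with $1\le k\le e$, together with a map $C\to X$ of degree $e-k$. The stratum with given $k$ therefore has dimension at most
$$k+\max\{\mu(e-k),\ \dim\Sigma_{e-k}\}.$$

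In Theorem A, Proposition 5.2(1) bounds this by $\mu-(\iota-1)k$. In Theorem B, Proposition 5.2(2) bounds it by
$$\max\{\mu-(\iota-1)k,\ \ \mu-(e+1-2gn)-(\iota-2)k\}.$$
So the boundary has dimension at most $\mu-1$, and at most $\mu-2$ if $\iota\ge3$. By Proposition 5.2, the same bounds hold for $\Sigma_e$.

**Conclusion.** Outside the boundary and $\Sigma_e$, the scheme $Q$ is smooth of dimension $\mu$. By the bounds above, this open set meets every component. Hence $Q$ is a generically smooth local complete intersection of pure dimension $\mu$. It is Cohen–Macaulay, so it is reduced. For $g=0$, the general point of each component is a free map.

If $\iota\ge3$, then $Q$ is also regular in codimension one, so it is normal by Serre's criterion. Being normal and connected, it is irreducible.

These properties pass to the dense open subscheme $\operatorname{Mor}_e(C,X)$. The bound on the singular locus in Theorem B is Proposition 5.2(2). ∎

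## 7. Sharpness

Linear subspaces give a well-known obstruction (compare [BR, §3]). It matches our hypotheses exactly.

**Proposition 7.1.** *Fix $n\ge2$, a multidegree $(d_1,\dots,d_r)$ and a curve $C$. Suppose that $\iota\le n/2$, or that $g\ge1$ and $\iota\le n/2+1$. Then there is a smooth $X$ of this type such that, for all large $e$, the scheme $\operatorname{Mor}_e(C,X)$ is not irreducible of dimension $\mu(e)$. If $\iota\le n/2$, its dimension exceeds $\mu(e)$.*

*Proof.* Put $\lambda=\lfloor n/2\rfloor$. Let $X$ be a general complete intersection containing a fixed linear space $\Lambda\cong\mathbb P^\lambda$. By Bertini's theorem, $X$ is smooth outside $\Lambda$.

Along $\Lambda$, the normal derivatives of the equations form a general $r\times(N-\lambda)$ matrix, whose $i$-th row consists of forms of degree $d_i-1$. Such a matrix drops rank in codimension $n-\lambda+1>\lambda$, hence nowhere on $\Lambda$. So $X$ is smooth.

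For large $e$,
$$\dim\operatorname{Mor}_e(C,\Lambda)=(\lambda+1)e+\lambda(1-g).$$
If $\iota\le\lambda$, this exceeds $\mu(e)$ for large $e$.

In the remaining case $\iota=\lambda+1$ and $g\ge1$, and this dimension is at least $\mu(e)$. If $\operatorname{Mor}_e(C,X)$ were irreducible of dimension $\mu(e)$, every map of degree $e$ would land in $\Lambda$.

But $\iota\ge2$. By [IM, Lemma 2.2], each $F_p(X)$ is defined by $\sum d_i\le N-1$ equations in $\mathbb P^{N-1}$, so it is nonempty. A degree $e$ cover of a line through a point $p\notin\Lambda$ gives a contradiction. ∎

Combining Theorem A with Proposition 7.1 answers the Problem:

> The spaces $\operatorname{Mor}_e(\mathbb P^1,X)$ have the expected dimension for all $e$ and all smooth complete intersections $X$ of a given type and dimension $n\ge2$ if and only if $\iota>n/2$. For hypersurfaces of degree $d$ in $\mathbb P^N$, this is the condition $N\ge2d-2$.
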